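# Adversarial Markov decision processes with bandit feedback: Gibbs forecasters and the minimax regret

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study episodic Markov decision processes with unknown transitions, adversarial losses and bandit feedback. With $H$ steps per episode, $S$ states per step, $A$ actions and $T$ episodes, the best regret bound known to us is of order $H^2S\sqrt{AT}$ [12], whereas the lower bound is $\sqrt{H^3SAT}$ [7]. Closing this gap was left open in [12]. We give a polynomial time algorithm whose regret is at most $\sqrt{H^3SAT}$, up to a logarithmic factor and an additive term polylogarithmic in $T$. The bound holds with high probability against adaptive adversaries. It also improves on the bounds known to us under full information. The main tool comes from the PAC-Bayesian approach to time series prediction [2]: for the quadratic loss, the Gibbs predictor satisfies an oracle inequality with a fast rate, even on dependent and misspecified data. We use this inequality to move the bias of importance sampling out of the leading term.

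## 1. Introduction

Markov decision processes (MDPs) are the standard model for sequential decisions that affect future observations. When the losses are the same in every episode, the cost of learning a finite MDP is well understood. The minimax regret is $\sqrt{H^3SAT}$ up to logarithmic factors, see [3, 7]. In many applications, however, the losses vary over time in a way that no statistical model describes. Following [8], one then lets an adversary choose them, and the objective is an inequality of the form

$$\text{loss of the learner}\ \le\ \text{loss of the best fixed policy}+\Delta(H,S,A,T).\tag{1.1}$$

When the transitions are known, the optimal remainder is $H\sqrt{SAT}$ [21]. (We omit logarithmic factors in this discussion.) When they are unknown, two kinds of feedback have been studied:

- Under *full information*, the whole loss function is revealed after each episode. The rate $H^2S\sqrt{AT}$ is obtained in [16]. Tiapkin, Chzhen and Stoltz [17] reach $\sqrt{H^7SAT}$ against an oblivious adversary.
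- Under *bandit feedback*, only the losses along the trajectory are revealed. Jin, Jin, Luo, Sra and Yu [12] prove the rate $H^2S\sqrt{AT}$ and leave open the gap with the lower bound. The algorithms of [13, 14] are also linear in $S$ in the worst case.

The additional $\sqrt S$ has a simple origin. To estimate a loss from bandit feedback, one divides by the probability of observing it. This probability depends on the $HS^2A$ unknown transition parameters. Replacing it by a confidence bound creates a bias, and the accumulated bias is at least of order $\sqrt{S^2AT}$ in the existing analyses.

In this paper we prove (1.1) with leading term $\sqrt{H^3SAT}$ under bandit feedback. For large $T$, adversarial losses are therefore no harder than fixed ones, up to a logarithm.

We build on the idea used by Alquier, Li and Wintenberger [2] to forecast time series. With the quadratic loss, a Gibbs predictor competes with a $d$-dimensional family of predictors at a cumulative cost $d\log n$ instead of $\sqrt{dn}$. The proof rests on the Donsker–Varadhan formula, and it requires neither independent data nor a correct model. We run such a predictor on the series of temporal difference errors observed at each state-action pair. The family of predictors contains, to first order, the unknown error on the importance weight. The forecast is then used to choose the sign of the next temporal difference error. As a result, the dimension $HS^2A$ appears only in a term polylogarithmic in $T$.

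Several other ingredients are borrowed. Loss estimates with a baseline are the doubly robust estimates of [15], and removing a first order bias by an auxiliary regression recalls targeted learning [18]. Our sign rule is in the spirit of approachability [4] and defensive forecasting [20]. We use mirror descent with the logarithmic barrier and a bonus tied to the largest past importance weight, as in [1, 9, 13]. The total variance argument is that of [3].

Section 2 sets the notation and Section 3 defines the forecaster and the algorithm. The assumptions are listed in Section 4. Section 5 gives the oracle inequality for the forecaster and Section 6 the regret bounds. The proofs are in Appendices A and B.

## 2. Notations

The states are split into disjoint layers $\mathcal S_1=\{s_1\},\mathcal S_2,\dots,\mathcal S_H$, each of size at most $S$, followed by a terminal state. There are $A\ge2$ actions and $T\ge2$ episodes. Let $\mathcal Z$ be the set of pairs $z=(s,a)$ with $s$ non-terminal, and put $N=|\mathcal Z|\le HSA$. Whenever $z$ and $s$ occur together without further explanation, $s$ is the state of $z$.

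From a pair $z$, the process moves to the next layer according to $P(\cdot|z)$. We write $PV(z)=\sum_{s'}P(s'|z)V(s')$. A policy $\pi$ assigns a distribution $\pi(\cdot|s)$ over actions to each state.

**Definition 1.** The occupancy $q^\pi(s)$ is the probability that policy $\pi$ visits $s$, and $q^\pi(s,a)=q^\pi(s)\pi(a|s)$.

In episode $t$ the learner follows a policy $\pi_t$, and the loss function is $\ell_t:\mathcal Z\to[0,1]$. We put $q_t=q^{\pi_t}$. Scalar products of functions are sums over $\mathcal Z$.

**Definition 2.** The regret is $R_T=\max_\pi\sum_{t=1}^T\langle q_t-q^\pi,\ell_t\rangle$.

Fix a confidence level $\varepsilon\in(0,1)$ and put $L=\log(4HSAT/\varepsilon)$, so that $L\geq2$. Let $n_t(z)$ be the number of visits to $z$ before episode $t$. Let $\hat P_t(\cdot|z)$ be the empirical distribution of the observed successors, taken uniform on the next layer if $n_t(z)=0$. The occupancy of $\pi_t$ under $\hat P_t$ is denoted by $\hat q_t$. Estimation errors are measured by

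$$b_t(z)=\min\Big(2,\frac{2SL}{n_t(z)}\Big),\qquad e_t=H\langle\hat q_t,b_t\rangle,\qquad e_t'=H\langle q_t,b_t\rangle,\qquad\omega_t=e_t+e'_t .$$

The learner can compute $e_t$, but not $e'_t$.

## 3. Gibbs forecaster and learning algorithm

### 3.1. The forecaster

Let $[u]=\max(-1,\min(u,1))$, and let $\nu$ be the standard Gaussian distribution on $\mathbb R^d$.

**Definition 3 (Gibbs forecaster).** Given a sample $(\phi_j,Y_j)_{j<i}$ in $\mathbb R^d\times[-1,1]$, the forecast at $\phi_i$ is

$$\hat Y_i=\int[\theta\cdot\phi_i]\,\hat\rho_i({\rm d}\theta),\qquad\hat\rho_i({\rm d}\theta)\propto\exp\Big(-\frac18\sum_{j<i}(Y_j-\theta\cdot\phi_j)^2\Big)\nu({\rm d}\theta).$$

We use one coordinate for each $(z,s')$ with $s'$ in the layer following $z$, and one additional coordinate. Thus $d\le2HS^2A$. The vector $\theta^*=(P,1)$ satisfies $\|\theta^*\|^2\le d$.

Let $G_t(s',s)$ be the probability, under $\pi_t$ and $\hat P_t$, that a trajectory started at $s'$ visits $s$. In particular $G_t(s,s)=1$. For $s\in\mathcal S_h$ with $\hat q_t(s)>0$, define the feature vector

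$$\phi_t(s)=\bigg(\Big(\frac{\hat q_t(z')G_t(s',s)}{\hat q_t(s)}\Big)_{(z',s')},\ 1-h\bigg).$$

Each of the first $h-1$ layers contributes $\hat q_t(s)$ to the next sum, and the other layers contribute zero:

$$\sum_{z',s'}\hat q_t(z')\hat P_t(s'|z')G_t(s',s)=(h-1)\hat q_t(s).\tag{3.1}$$

Consequently,

$$v^*_t(s):=\theta^*\cdot\phi_t(s)=\frac1{\hat q_t(s)}\sum_{z',s'}\hat q_t(z')(P-\hat P_t)(s'|z')G_t(s',s).\tag{3.2}$$

This is the first order approximation of the relative error $v_t(s)=q_t(s)/\hat q_t(s)-1$.

### 3.2. The algorithm

The parameters are

$$\beta=\sqrt{\frac{HT}{SA}}+40000\,H^5S^2AL^2,\qquad\gamma=\frac{324L}{\beta}\le\frac1{4H}.$$

The algorithm maintains weights $x_t(z)\in[1/T,1]$, which need not form an occupancy measure.

**Definition 4 (Algorithm).** Start from $x_1\equiv1$ and $m_0\equiv0$. In episode $t$, proceed as follows.

1. *Policy.* Put $x_t(s)=\sum_ax_t(s,a)$ and $\pi_t(a|s)=x_t(s,a)/x_t(s)$. Let $m_t(z)$ be the smallest power of two that is at least $\max_{\tau\le t}1/x_\tau(z)$. Call a state $s$, and its pairs, *active* if $\hat q_t(s)\ge\max(x_t(s)/4,\ 9e_t)$.

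2. *Forecast.* For active $z$, let $\hat v_t(z)$ be the Gibbs forecast at $\phi_t(s)$. The sample consists of the points $(\phi_\tau(s),Y_\tau(z))$, $\tau<t$, such that $z$ was active and visited in episode $\tau$ and $m_\tau(z)=m_t(z)$.

3. *Sign.* Put $\sigma_t(z)=+1$ if $z$ is active and $\hat q_t(s)\ge x_t(s)(1-\hat v_t(z))$. Otherwise put $\sigma_t(z)=-1$.

4. *Baseline.* Let $V_t=0$ at the terminal state. For $h=H,\dots,1$ and $z$ in layer $h$, put
$$Q_t(z)=\begin{cases}\hat P_tV_t(z)+2\sigma_t(z)&\text{if }b_t(z)\le1/(16H^2),\\2(H-h+1)\sigma_t(z)&\text{otherwise,}\end{cases}$$
and then $V_t(s)=\sum_a\pi_t(a|s)Q_t(s,a)$ and $D_t(z)=Q_t(z)-V_t(s)$.

5. *Observation.* Follow $\pi_t$. If $z$ is visited and followed by $s'$, put $\delta_t(z)=\ell_t(z)+V_t(s')-Q_t(z)$. If $z$ is not visited, put $\delta_t(z)=0$. For active $z$, put
$$Y_t(z)=\frac{\delta_t(z)}{16H\,m_t(z)\,\hat q_t(z)}.$$

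6. *Update.* Put
$$g_t(z)=D_t(z)+\frac{\delta_t(z)-\gamma\delta_t(z)^2}{x_t(z)}+\frac12\mathbf 1\{z\text{ inactive}\}-\beta\big(m_t(z)-m_{t-1}(z)\big).$$
Let $1/x_{t+1}(z)$ be the point of $[1,T]$ closest to $1/x_t(z)+g_t(z)/(8\beta)$.

By backward induction, $|Q_t|$ and $|V_t|$ are at most $2(H-h+1)$ on layer $h$. Hence

$$|D_t(z)|\le4H,\qquad|\delta_t(z)|\le4H.\tag{3.3}$$

An active pair satisfies $\hat q_t(z)\ge x_t(z)/4\ge1/(4m_t(z))$. So $|Y_t(z)|\le1$, as Definition 3 requires.

Each Gibbs distribution is Gaussian and is maintained by rank one updates. Each forecast is the mean of a clipped real Gaussian variable. An episode therefore costs a number of arithmetic operations and of evaluations of the Gaussian density and distribution function that is polynomial in $H$, $S$ and $A$.

### 3.3. Overview of the results

Put

$$\Delta_t(z)=\ell_t(z)+PV_t(z)-Q_t(z).$$

The term $\delta_t(z)/x_t(z)$ estimates $\Delta_t(z)$ with bias $(q_t(s)/x_t(s)-1)\Delta_t(z)$. The baseline makes the sign of $\Delta_t(z)$ opposite to $\sigma_t(z)$, whatever the loss is. A learner who knew the sign of $q_t(s)-x_t(s)$ could thus make the bias nonpositive, which is the direction needed for a regret bound.

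This sign is unknown, and step 3 may often get it wrong. We show that its total performance is nevertheless almost as good as if the sign were known. The reason is that the forecaster competes with $\theta^*$ at a fast rate.

## 4. Main assumptions

The assumptions are those of [12]. We need no condition on mixing or on the reachability of states.

**Assumption Kernel:** the kernel $P$ is unknown and is the same in all episodes. Given the whole past, the successor of a visited pair $z$ has distribution $P(\cdot|z)$.

**Assumption Loss:** the function $\ell_t:\mathcal Z\to[0,1]$ is chosen before episode $t$ starts. It may depend on $P$, on the algorithm and on all previous episodes.

**Assumption Bandit:** the learner observes its trajectory and the values of $\ell_t$ at the $H$ visited pairs only.

We write $\mathbb E_t$ for the expectation given everything that precedes episode $t$, including $\ell_t$. In particular $\mathbb E_t\delta_t(z)=q_t(z)\Delta_t(z)$.

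## 5. Fast rate oracle inequality

The series $Y_t(z)$ is neither stationary nor mixing, so we need a sequential counterpart of the fast rate inequality of [2]. Inequalities of this form are known, see [19, 10, 5]. We claim no novelty for the next statement and include its short proof for completeness.

**Theorem 1.** *Let $n\ge1$ and $B\ge1$. Let $\|\phi_i\|\le B$ and $|Y_i|\le1$ for $i\le n$. Then, for every $\theta\in\mathbb R^d$,*

$$\sum_{i=1}^n(Y_i-\hat Y_i)^2\le\sum_{i=1}^n(Y_i-\theta\cdot\phi_i)^2+4\|\theta\|^2+4d\log(nB^2)+1.$$

Expanding the squares and dropping $\sum_i\hat Y_i^2$ gives the form we use:

$$2\sum_{i=1}^nY_i\,(\theta\cdot\phi_i-\hat Y_i)\le\sum_{i=1}^n(\theta\cdot\phi_i)^2+4\|\theta\|^2+4d\log(nB^2)+1.\tag{5.1}$$

For $\theta=\theta^*$, the left-hand side is linear in the estimation error $v_t^*$, while the right-hand side is quadratic in it. The errors add up to a multiple of $\sqrt T$, but their squares add up to a power of $\log T$.

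## 6. Regret bounds

### 6.1. General result

**Theorem 2.** *Assume **Kernel**, **Loss** and **Bandit**. There is a universal constant $C$ such that the algorithm of Definition 4 satisfies, with probability at least $1-\varepsilon$,*

$$R_T\le C\Big(L\sqrt{H^3SAT}+H^6S^3A^2L^3\Big),\qquad L=\log\frac{4HSAT}\varepsilon .$$

Compared with [12], the leading term is smaller by a factor $\sqrt{HS}$, up to logarithms. As there, the algorithm runs in polynomial time and the bound holds with high probability. Compared with [17], the leading term is smaller by a factor $H^2$, although the feedback is weaker and the adversary may be adaptive.

### 6.2. Corollary: the minimax rate

We recall the lower bound of Domingues, Ménard, Kaufmann and Valko [7]; see also [11]. Suppose that, for some integer $k$,

$$S=3+\frac{A^k-1}{A-1}\ge6,\qquad H\ge3k,\qquad T\ge HSA.\tag{6.1}$$

Then every algorithm has expected regret at least $c\sqrt{H^3SAT}$ on some MDP with a fixed and known loss function, where $c>0$ is universal.

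**Corollary 1.** *Assume (6.1) and $T\ge H^9S^5A^3\log^4(HSAT)$. Then, for universal constants $c,C>0$,*

$$c\sqrt{H^3SAT}\ \le\ \inf_{\text{algorithms}}\ \sup_{P,\ \text{adversaries}}\mathbb E R_T\ \le\ C\sqrt{H^3SAT}\,\log(HSAT).$$

*This holds under bandit feedback and under full information, for oblivious and for adaptive adversaries.*

*Proof.* The lower bound covers all four cases, since its loss function is fixed and known. For the upper bound, apply Theorem 2 with $\varepsilon=1/T$ and use $R_T\le HT$ on the exceptional event. The condition on $T$ makes the second term of Theorem 2 at most a constant times the first. ∎

We have not optimized the constants or the second term. The exact logarithmic factor, and the minimax regret for smaller $T$, are not settled here.

## Appendix A. A general inequality for the loss estimates

Define

$$\alpha_t(z)=\ell_t(z)+PV_t(z)-V_t(s)=D_t(z)+\Delta_t(z),\qquad|\alpha_t(z)|\le4H.$$

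The terms in $V_t$ telescope along a trajectory. Hence $\langle q^\pi,\alpha_t\rangle=\langle q^\pi,\ell_t\rangle-V_t(s_1)$ for every policy $\pi$. Moreover $\sum_a\pi_t(a|s)D_t(s,a)=0$, so that

$$\langle q_t,D_t\rangle=\langle x_t,D_t\rangle=0.\tag{A.1}$$

With $W_t=\sum_z\delta_t(z)$ we get $\langle q_t,\alpha_t\rangle=\langle q_t,\Delta_t\rangle=\mathbb E_tW_t$. Therefore

$$R_T=\max_\pi\sum_{t=1}^T\big(\mathbb E_tW_t-\langle q^\pi,\alpha_t\rangle\big).\tag{A.2}$$

Theorem 2 will follow from (A.2) and from the next result, which does not involve any comparison policy.

**Theorem 3.** *Under the assumptions of Theorem 2, with probability at least $1-3NTe^{-L}$,*

$$\forall z\in\mathcal Z,\qquad\sum_{t=1}^Tg_t(z)\le\sum_{t=1}^T\alpha_t(z).$$

## Appendix B. Proofs

### B.1. Preliminaries

We write $\mathcal K$ for the Kullback divergence.

**Lemma 1 (Donsker–Varadhan, see [2]).** *For probability measures $\nu,\rho$ and measurable $f\ge0$,*

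$$-\log\int e^{-f}{\rm d}\nu\le\int f\,{\rm d}\rho+\mathcal K(\rho,\nu).$$

**Lemma 2.** *Let $X_t$ be determined at the end of episode $t$, and let $B,\lambda>0$ be constants. Each of the following holds with probability at least $1-e^{-L}$, all sums being over $t\le T$.*

1. *If $0\le X_t\le B$, then $\sum X_t\le2\sum\mathbb E_tX_t+BL$.*
2. *If $0\le X_t\le B$, then $\sum\mathbb E_tX_t\le2\sum X_t+2BL$.*
3. *If $\lambda|X_t|\le1/2$, then $\sum(X_t-\mathbb E_tX_t)\le\lambda\sum X_t^2+L/\lambda$.*
4. *If $\lambda|X_t|\le1$, then $\sum(X_t-\mathbb E_tX_t)\le\lambda\sum\mathbb E_tX_t^2+L/\lambda$.*

*Proof.* For the first two claims, use $e^u\le1+2u$ and $e^{-u}\le1-u/2$ on $[0,1]$, with $u=X_t/B$. For the last two, use $e^{u-u^2}\le1+u$ for $|u|\le1/2$ and $e^u\le1+u+u^2$ for $|u|\le1$, with $u=\lambda X_t$. Together with $1+u\le e^u$, each inequality gives an exponential supermartingale starting at $1$. Markov's inequality concludes. ∎

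We also use the Hellinger distance $\mathfrak h(p,p')=\|\sqrt p-\sqrt{p'}\|_2$. It does not increase under a Markov kernel, and $\mathfrak h^2\le\min(2,\mathcal K)$. It dominates the total variation distance, so that

$$\Big|\sum(p-p')f\Big|\le\mathfrak h(p,p')\,(\max f-\min f).\tag{B.1}$$

If $0\le f\le1$, the identity $p-p'=2\sqrt{p'}(\sqrt p-\sqrt{p'})+(\sqrt p-\sqrt{p'})^2$ and the Cauchy–Schwarz inequality give

$$\Big|\sum(p-p')f\Big|\le2\,\mathfrak h(p,p')\Big(\sum p'f\Big)^{1/2}+\mathfrak h(p,p')^2.\tag{B.2}$$

### B.2. Proof of Theorem 1

The function $u\mapsto e^{-(Y_i-u)^2/8}$ is concave on $[-1,1]$, and clipping does not increase the distance to $Y_i$. By Jensen's inequality,

$$e^{-(Y_i-\hat Y_i)^2/8}\ge\int e^{-(Y_i-\theta'\cdot\phi_i)^2/8}\,\hat\rho_i({\rm d}\theta').$$

The product of the right-hand sides over $i\le n$ equals $\int\exp(-\frac18\sum_i(Y_i-\theta'\cdot\phi_i)^2)\,\nu({\rm d}\theta')$. Lemma 1 then gives, for every $\rho$,

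$$\sum_i(Y_i-\hat Y_i)^2\le\int\sum_i(Y_i-\theta'\cdot\phi_i)^2\rho({\rm d}\theta')+8\mathcal K(\rho,\nu).$$

Take $\rho=\mathcal N(\theta,\tau^2I)$ with $\tau^2=1/(nB^2)\le1$. The integral is at most $\sum_i(Y_i-\theta\cdot\phi_i)^2+1$, and $2\mathcal K(\rho,\nu)\le\|\theta\|^2+d\log(nB^2)$. ∎

### B.3. Technical lemmas for the proofs of Theorems 2 and 3

**Lemma 3.** *There is an event $\mathcal E$, of probability at least $1-NTe^{-L}$, on which*

$$\forall t,z,\quad\mathfrak h^2\big(P(\cdot|z),\hat P_t(\cdot|z)\big)\le b_t(z),\qquad\text{and}\qquad\sum_te'_t\le7H^2S^2AL^2 .$$

*Proof.* The successors observed at $z$ may be taken as the first terms of an iid sequence with law $p=P(\cdot|z)$. By the method of types [6], the empirical law $\hat p_n$ of its first $n$ terms satisfies $\mathbb P(\mathcal K(\hat p_n,p)>u)\le(n+1)^Se^{-nu}$. For $u=2SL/n$ and $1\le n<T$, this is at most $e^{-L}$. So the first claim fails with probability at most $N(T-1)e^{-L}$.

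Let $X_t\in[0,2H]$ be the sum of $b_t$ over the pairs visited in episode $t$. Each visit increases a count by one, so

$$\sum_tX_t\le N\big(2+2SL(1+\log T)\big)\le3NSL^2.$$

By Lemma 2(2), with probability at least $1-e^{-L}$,

$$\sum_t\langle q_t,b_t\rangle\le6NSL^2+4HL\le7HS^2AL^2.\qquad∎$$

**Lemma 4.** *On $\mathcal E$ the following hold.*

1. $\sum_t\omega_t\le49H^4S^2AL^2$.
2. *If $s$ is inactive, then $q_t(s)\le x_t(s)/2+20e_t$.*
3. *If $s$ is active, then*
$$\max\big(|v_t(s)|,|v^*_t(s)|\big)\le\frac73\sqrt{\frac{e_t}{\hat q_t(s)}}\le\frac79,\qquad|v_t(s)-v_t^*(s)|\le\frac{\omega_t}{\hat q_t(s)}.$$
*In particular $x_t(s)/18\le q_t(s)\le2\hat q_t(s)$.*

*Proof.* We drop the index $t$. Let $q_{(h)}$ and $\hat q_{(h)}$ be the restrictions of $q$ and $\hat q$ to the pairs of layer $h$. Their Hellinger distance equals that of their state marginals, because the policy is the same. Therefore

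$$\mathfrak h(q_{(h+1)},\hat q_{(h+1)})\le\mathfrak h(q_{(h)}P,q_{(h)}\hat P)+\mathfrak h(q_{(h)}\hat P,\hat q_{(h)}\hat P)\le\langle q_{(h)},b\rangle^{1/2}+\mathfrak h(q_{(h)},\hat q_{(h)}).$$

The same holds with the roles of $P$ and $\hat P$ exchanged. Summing over layers and using the Cauchy–Schwarz inequality, we obtain

$$\mathfrak h^2(q_{(h)},\hat q_{(h)})\le\min(e,e')\quad\text{for all }h.\tag{B.3}$$

Since $\hat q\le2q+2(\sqrt q-\sqrt{\hat q})^2$ and $b\le2$, this gives $e\le2e'+4H^2e'$. Thus $\omega\le7H^2e'$, and claim 1 follows from Lemma 3.

Inequality (B.3) also gives $q(s)\le2\hat q(s)+2e$. An inactive state has $\hat q(s)\le x(s)/4+9e$, which proves claim 2.

Now let $s$ be active. By (B.2) and (B.3), $\hat q(s)|v(s)|\le2\sqrt{e\,\hat q(s)}+e$. Write $G=G(\cdot,s)$. By (3.2), (B.2), the Cauchy–Schwarz inequality and (3.1),

$$\hat q(s)|v^*(s)|\le\sum_{z'}\hat q(z')\Big(2\sqrt{b(z')\hat PG(z')}+b(z')\Big)\le2\sqrt{e\,\hat q(s)}+e.$$

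As $e\le\hat q(s)/9$, the first inequality of claim 3 follows.

Along a true trajectory stopped at the layer of $s$, the function $G$ starts at $\hat q(s)$ and ends at the indicator of a visit to $s$. Summing its expected increments gives

$$q(s)-\hat q(s)=\sum_{z'}q(z')(P-\hat P)G(z').$$

We subtract (3.2) multiplied by $\hat q(s)$, and use (B.1), the Cauchy–Schwarz inequality and (B.3):

$$\hat q(s)|v(s)-v^*(s)|\le\sum_{z'}|q(z')-\hat q(z')|\sqrt{b(z')}\le\sqrt{H\min(e,e')}\,\sqrt{2\langle q+\hat q,b\rangle}\le\omega.$$

Finally, $|v(s)|\le7/9$ and $\hat q(s)\ge x(s)/4$ give the bounds on $q(s)$. ∎

**Lemma 5.** *On $\mathcal E$, we have $\Delta_t(z)\in[-4H,0]$ if $\sigma_t(z)=+1$, and $\Delta_t(z)\in[1,4H]$ if $\sigma_t(z)=-1$. Moreover, with $M_t=\sum_z\delta_t(z)^2$,*

$$\Gamma:=\sum_t\big(\mathbb E_tM_t+\langle q_t,D_t^2\rangle\big)\le28H^2T+\beta.$$

*Proof.* We drop the index $t$. The bound $|\Delta|\le4H$ is obtained like (3.3). Call $z$ *known* if $b(z)\le1/(16H^2)$.

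For a known pair, (B.1) gives $|(P-\hat P)V(z)|\le1$. Then $\Delta=\ell+(P-\hat P)V-2\sigma$ lies in $[-3,0]$ if $\sigma=+1$ and in $[1,4]$ if $\sigma=-1$. For any other pair in layer $h$, we have $|PV|\le2(H-h)$. Then $\Delta\le-1$ if $\sigma=+1$ and $\Delta\ge2$ if $\sigma=-1$. This proves the first claim.

Let $U$ be the total mass that $q$ gives to the pairs that are not known. Then $U\le16H^2\langle q,b\rangle=16He'$. Let $z_h=(s_h,a_h)$ be the trajectory and put $\xi_h=V(s_{h+1})-PV(z_h)$. Both $D(z_h)$ and $\xi_h$ are conditionally centered, so

$$\mathbb E_t\big[V(s_{h+1})^2-V(s_h)^2\big]=\mathbb E_t\big[\xi_h^2+D(z_h)^2+(PV(z_h))^2-Q(z_h)^2\big].$$

The left-hand sides add up to $-V(s_1)^2\le0$. We always have $|PV\pm Q|\le4H$, and $|PV-Q|\le3$ at known pairs. Hence

$$\sum_h\mathbb E_t\big[\xi_h^2+D(z_h)^2\big]\le4H(3H+4HU).$$

Also $\mathbb E_tM_t=\sum_h\mathbb E_t\xi_h^2+\langle q,\Delta^2\rangle$, and $\langle q,\Delta^2\rangle\le16H+16H^2U$. So the $t$-th term of $\Gamma$ is at most $28H^2+512H^3e'_t$. By Lemma 3, $512H^3\sum_te'_t\le\beta$. ∎

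### B.4. Proof of Theorem 3

Fix $z=(s,a)$. We write $\delta_t,\Delta_t,m_t,\hat v_t,Y_t$ for the values at $z$, and $v_t,v_t^*$ for the values at $s$.

If $z$ is active, put $r_t=x_t(s)/\hat q_t(s)\le4$ and $k_t=1-r_t([v^*_t]-\hat v_t)$. If $z$ is inactive, put $k_t=1$. Then $|k_t|\le9$, and $k_t$ is determined before episode $t$. Let $X_t=k_t\delta_t/x_t(z)$.

On $\mathcal E$ we have $[v_t^*]=v_t^*$ in active episodes, by Lemma 4. Since $r_t/x_t(z)=1/\hat q_t(z)$,

$$\frac{\delta_t}{x_t(z)}=X_t+F_t,\qquad F_t=\begin{cases}16H\,m_t\,Y_t\,(v^*_t-\hat v_t)&\text{if }z\text{ is active},\\0&\text{otherwise.}\end{cases}\tag{B.4}$$

We bound in turn the conditional mean of $X_t$, its fluctuations, and the sum of the $F_t$. Lemma 2 is always applied on the whole probability space, and its conclusions are then used on $\mathcal E$.

*Step 1: the conditional mean.* We claim that on $\mathcal E$,

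$$\mathbb E_tX_t+\tfrac12\mathbf 1\{z\text{ inactive}\}\le\Delta_t+112H\omega_tm_T.\tag{B.5}$$

Note that $\mathbb E_tX_t=k_t\Delta_t\,q_t(s)/x_t(s)$ and $1/x_t(s)\le1/x_t(z)\le m_T$.

If $z$ is inactive, then $\Delta_t\in[1,4H]$ by Lemma 5. Lemma 4(2) gives

$$\mathbb E_tX_t-\Delta_t\le\Big(-\frac12+\frac{20e_t}{x_t(s)}\Big)\Delta_t\le-\frac12+80He_tm_T.$$

If $z$ is active, write $k_t=\big(1-r_t(1-\hat v_t)\big)+r_t(1-v_t^*)$. Since $r_tq_t(s)/x_t(s)=1+v_t$,

$$\mathbb E_tX_t-\Delta_t=\frac{q_t(s)}{x_t(s)}\big(1-r_t(1-\hat v_t)\big)\Delta_t+(v_t-v^*_t-v_tv^*_t)\Delta_t.$$

By step 3 of the algorithm, $\sigma_t(z)=+1$ exactly when $1-r_t(1-\hat v_t)\ge0$. So the first term is nonpositive by Lemma 5. By Lemma 4(3), the second term is at most

$$4H\,\frac{\omega_t+6e_t}{\hat q_t(s)}\le\frac{112H\omega_t}{x_t(s)}.$$

This proves (B.5).

*Step 2: the fluctuations.* The possible values of $m_t$ are $2^j$ with $0\le j\le\lceil\log_2T\rceil$. There are at most $\min(T,2L)$ of them.

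For each $j$, apply Lemma 2(3) to $X_t\mathbf 1\{m_t=2^j\}$ with $\lambda=\gamma/(81\cdot2^j)$. This is allowed because $|X_t|\le36Hm_t$ and $\gamma\le1/(4H)$. When $m_t=2^j$, we have $\lambda X_t^2\le\gamma\delta_t^2/x_t(z)$. We sum over the $j$ with $2^j\le m_T$. With probability at least $1-Te^{-L}$,

$$\sum_t(X_t-\mathbb E_tX_t)\le\gamma\sum_t\frac{\delta_t^2}{x_t(z)}+\frac{162L}\gamma m_T=\gamma\sum_t\frac{\delta_t^2}{x_t(z)}+\frac\beta2m_T.\tag{B.6}$$

*Step 3: the oracle inequality.* Let $\mathcal T$ be the set of episodes in which $z$ is active and visited, and let $\mathcal T_j=\{t\in\mathcal T:m_t=2^j\}$. Outside $\mathcal T$ we have $F_t=0$.

On $\mathcal T_j$, the $\hat v_t$ are the successive Gibbs forecasts for the sequence $(\phi_t(s),Y_t)_{t\in\mathcal T_j}$. Theorem 1 is deterministic, so it applies to this random sequence. An active state has $\hat q_t(s)\ge1/(4T)$, whence $\|\phi_t(s)\|\le\|\phi_t(s)\|_1\le5HST$. For $\theta=\theta^*$, the remainder in (5.1) is therefore at most $4d+12dL+1\le15dL$. We obtain

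$$\sum_{t\in\mathcal T_j}F_t\le8H\,2^j\Big(\sum_{t\in\mathcal T_j}(v^*_t)^2+15dL\Big).$$

Next apply Lemma 2(1) to $[v_t^*]^2\mathbf 1\{t\in\mathcal T\}$. On $\mathcal E$, Lemma 4(3) bounds its conditional mean by $2\hat q_t(s)\cdot6e_t/\hat q_t(s)=12e_t$. Hence, on $\mathcal E$ and outside an event of probability at most $e^{-L}$,

$$\sum_tF_t\le8Hm_T\Big(24\sum_te_t+L+30dL\Big)\le Hm_T\Big(192\sum_t\omega_t+248dL\Big).\tag{B.7}$$

*Conclusion.* By Lemma 4(1) and $d\le2HS^2A$,

$$H\Big(304\sum_t\omega_t+248dL\Big)\le20000H^5S^2AL^2\le\frac\beta2.$$

Combining (B.4)–(B.7) thus gives

$$\sum_t\Big(\frac{\delta_t-\gamma\delta_t^2}{x_t(z)}+\frac12\mathbf 1\{z\text{ inactive}\}\Big)-\beta m_T\le\sum_t\Delta_t.$$

Adding $\sum_tD_t(z)$ to both sides yields the claim for $z$. After a union bound over $z$, the total failure probability, including that of $\mathcal E$, is at most $(NT+N(T+1))e^{-L}\le3NTe^{-L}$. ∎

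### B.5. Proof of Theorem 2

We work on the event constructed in the proof of Theorem 3, which is contained in $\mathcal E$. We also apply Lemma 2(1) to $M_t\le16H^3$, and Lemma 2(4) to $-W_t$ with $\lambda=1/\beta$, noting that $|W_t|\le4H^2\le\beta$. This gives

$$\sum_tM_t\le2\sum_t\mathbb E_tM_t+16H^3L,\qquad\sum_t(\mathbb E_tW_t-W_t)\le\frac1\beta\sum_t\mathbb E_tW_t^2+\beta L.\tag{B.8}$$

All these statements hold together with probability at least $1-(3NT+2)e^{-L}\ge1-\varepsilon$.

*Step 1: mirror descent.* Put $\eta=1/(8\beta)$ and fix $z$. The sequence $m_t(z)$ increases at most $2L$ times. When it increases at time $t$, we have $m_t(z)\le2/x_t(z)$, and hence

$$x_t(z)\big(m_t(z)-m_{t-1}(z)\big)\le2.\tag{B.9}$$

With (3.3), this gives $|x_t(z)g_t(z)|\le13H+2\beta\le1/(2\eta)$.

Let $u\in[1/T,1]$ and $\psi(y)=uy-\log y$. This function is convex and is minimal at $1/u\in[1,T]$, so projecting $y$ on $[1,T]$ does not increase it. We use $-\log(1+w)\le-w+w^2$ for $|w|\le1/2$. Omitting the argument $z$,

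$$\psi(1/x_{t+1})-\psi(1/x_t)\le\eta ug_t-\log(1+\eta x_tg_t)\le\eta(u-x_t)g_t+\eta^2x_t^2g_t^2 .$$

Moreover $\psi(1)-\psi(y)\le\log T\le L$ on $[1,T]$. Given a policy $\pi$, choose $u(z)=\max(q^\pi(z),1/T)$ and sum over $t$ and $z$:

$$\sum_t\langle x_t,g_t\rangle\le\sum_t\langle u,g_t\rangle+8\beta NL+\eta\sum_{t,z}x_t(z)^2g_t(z)^2.\tag{B.10}$$

*Step 2: the three sums in (B.10).* By Theorem 3 and $|\alpha_t|\le4H$,

$$\sum_t\langle u,g_t\rangle\le\sum_t\langle u,\alpha_t\rangle\le\sum_t\langle q^\pi,\alpha_t\rangle+4HN.$$

Let $J$ be the sum of $x_t(z)$ over all $(t,z)$ with $z$ inactive in episode $t$. By (A.1) and (B.9),

$$\sum_t\langle x_t,g_t\rangle\ge\sum_tW_t-\gamma\sum_tM_t+\frac J2-4\beta NL.$$

For active $z$, Lemma 4(3) gives $x_t(z)^2\le x_t(z)\le18q_t(z)$. For inactive $z$, we have $x_t(z)^2(D_t(z)+1/2)^2\le21H^2x_t(z)$. In all cases $|\delta_t-\gamma\delta_t^2|\le2|\delta_t|$. Using $(a+b+c)^2\le3(a^2+b^2+c^2)$ and (B.9), we get

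$$\eta\sum_{t,z}x_t(z)^2g_t(z)^2\le\frac3{8\beta}\Big(18\sum_t\langle q_t,D_t^2\rangle+21H^2J+4\sum_tM_t+8\beta^2NL\Big).$$

We insert these three bounds in (B.10). The terms in $J$ can be dropped because $63H^2/(8\beta)\le1/2$. Since $\gamma\ge7/\beta$, we obtain

$$\sum_t\big(W_t-\langle q^\pi,\alpha_t\rangle\big)\le16\beta NL+2\gamma\sum_t\big(M_t+\langle q_t,D_t^2\rangle\big)\le16\beta NL+4\gamma\Gamma+32\gamma H^3L,\tag{B.11}$$

where the last inequality uses (B.8). This holds for all $\pi$ simultaneously.

*Step 3: conclusion.* Along the trajectory $z_1,\dots,z_H$ of episode $t$,

$$W_t=\sum_h\ell_t(z_h)-V_t(s_1)-\sum_hD_t(z_h).$$

The $D_t(z_h)$ are martingale differences within the episode, so $\mathbb E_tW_t^2\le18H^2+2\langle q_t,D_t^2\rangle$. From (A.2), (B.8) and (B.11),

$$R_T\le16\beta NL+4\gamma\Gamma+32\gamma H^3L+\frac{18H^2T+2\Gamma}\beta+\beta L.$$

Lemma 5 and $\gamma=324L/\beta\le1/(4H)$ now give, for a universal constant $C'$,

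$$R_T\le C'L\Big(\beta HSA+\frac{H^2T}\beta\Big).$$

By the definition of $\beta$, the term in parentheses is at most $2\sqrt{H^3SAT}+40000H^6S^3A^2L^2$. ∎
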